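\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sE}{\mathsf E}
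\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Central multipliers of $L^p$ on semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected semisimple Lie group of any real rank, with finite center and no compact factors. We prove that $L^p(G)$ admits nontrivial bounded operators commuting with both left and right translations when $p$ is close to $2$, and admits none when $p\leq4/3$ or $p\geq4$. Our examples include the projection onto every discrete series.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Existence of central multipliers}

Let $G\neq1$ be a connected semisimple Lie group with finite center and no compact factors, and let $1<p<\infty$. A \emph{central multiplier} of $L^p(G)$ is a bounded operator that commutes with all left and all right translations. These operators form an algebra $\cZ_p(G)$. We call a central multiplier \emph{trivial} if it is a linear combination of translations by elements of the center of $G$. For $p=2$, the Plancherel theorem identifies $\cZ_p(G)$ with the algebra of essentially bounded functions on the tempered dual. We are concerned with whether any nontrivial central multiplier exists for $p\neq2$.

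\begin{theorem}\label{th:main}
There exists $\varepsilon>0$, depending on $G$, such that
\begin{enumerate}
\item if $|1/p-1/2|<\varepsilon$, then $\cZ_p(G)$ has infinite dimension;
\item if $|1/p-1/2|\geq1/4$, then every element of $\cZ_p(G)$ is trivial.
\end{enumerate}
\end{theorem}

The question belongs to the program of analysis on the group manifold proposed by Stein \cite[Part~III]{Ste71}. For compact groups, central multipliers are abundant by the work of N.~Weiss \cite{Wei72}, Coifman--Weiss \cite{CW74}, and Strichartz \cite{Str74}. For noncompact groups, the known results point the other way. Ragozin and Rothschild \cite{RR72} proved that a finite central measure on $G$ is supported on the center, so there are no nontrivial examples for $p=1$. In the flat analogue, Kenig and Tomas \cite{KT79} used the method of Fefferman \cite{Fef71} to obtain negative results, for all $p\neq2$, on Fourier multipliers invariant under indefinite orthogonal groups. The theorems of Clerc--Stein \cite{CS74} and Anker \cite{Ank90} give many operators on $L^p(G/K)$, but as operators on $L^p(G)$ these commute with translations on one side only. We know of no nontrivial element of $\cZ_p(G)$ with $p\neq2$ in the literature.

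Part (1) comes from a multiplier theorem. Let $G=KAN$ be an Iwasawa decomposition with Weyl group $W$. The right translates of $L^2(G/K)$ span a subspace of $L^2(G)$, whose closure is a direct integral of multiples of the spherical principal series $\pi_\lambda$, for imaginary $\lambda\in\fa_\C^*$ modulo $W$. Given a bounded $W$-invariant function $\mu$, let $T_\mu\in\cZ_2(G)$ act by $\mu(\lambda)$ on this direct integral and by zero on its orthogonal complement.

\begin{theorem}\label{th:spherical}
There is a $W$-invariant polynomial $\varpi$ on $\fa_\C^*$, positive at every regular imaginary point, with the following property. For every $\delta>0$, there exists $\varepsilon>0$ such that $T_{\varpi\mu}$ is bounded on $L^p(G)$ whenever
\begin{itemize}
\item $|1/p-1/2|<\varepsilon$, and
\item $\mu$ is a $W$-invariant holomorphic function on the tube $|\mathrm{Re}\,\lambda|<\delta$, such that $(1+|\lambda|)^n\mu(\lambda)$ is bounded for every $n$.
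\end{itemize}
\end{theorem}

Theorem \ref{th:main}(1) follows by taking $\mu$ to be $e^{\langle\lambda,\lambda\rangle}$ times an arbitrary $W$-invariant polynomial.

\begin{remark}
We add two comments on the scope of these results.
\begin{enumerate}
\item Holomorphy in a tube is necessary, as one sees by restricting to $L^p(G/K)$ and using \cite{CS74}.
\item We do not determine the largest $\varepsilon$ in Theorem \ref{th:main}, and we do not claim that the factor $\varpi$ is necessary.
\end{enumerate}
\end{remark}

\subsection{Application to discrete series}

Let $\pi$ be a discrete series representation of $G$. The orthogonal projection $\mathsf P_\pi$ of $L^2(G)$ onto its $\pi$-isotypic subspace is convolution with a multiple of a discrete series character.

\begin{theorem}\label{th:discrete}
There exists $\varepsilon>0$, depending only on $G$, such that $\mathsf P_\pi$ is bounded on $L^p(G)$ for every discrete series representation $\pi$ and every $p$ with $|1/p-1/2|<\varepsilon$.
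\end{theorem}

\begin{remark}
The theorem controls all $K$-types at once, and $\pi$ need not be integrable. The number $\varepsilon$ has to depend on $G$. Indeed, if $\mathsf P_\pi$ is bounded on $L^p(G)$, then the $K$-finite matrix coefficients of $\pi$ lie in $L^p(G)$. For $\mathrm{SU}(n,1)$ acting on the Bergman space of the ball, this forces $p>2n/(n+1)$.
\end{remark}

\subsection{Strategy of proofs}

Let $B$ be the minimal parabolic subgroup opposite to $N$, so that $BN$ is open and of full measure in $G$. In Section \ref{s:square}, we study the operator
\begin{equation}\label{eq:theta}
\Theta(\psi)F(bx)=\int_G\psi(g)F(bgx)\,dg,\qquad b\in B,\ x\in N,
\end{equation}
and prove an $L^p$ bound for the square function formed from its conjugates under $A$. This operator is a convolution on the group $B\times N$, with a kernel that narrowly fails to be integrable. When $\psi$ has cancellation along $N$, the curvature of the orbits of $A$ saves a small power of the simple root coordinates of the $N$-variable. The estimate behind this saving goes back to Ricci and Stein \cite{RS88}. It implies that the part of the kernel at distance $k$ from the identity has norm $O(e^{-\eta k})$ on $L^2$. On $L^4$ and $L^{4/3}$, we lose at most $e^{Ck}$, so interpolation gives a convergent sum for $p$ near $2$. We combine the different scales by Littlewood--Paley theory, in the manner of \cite{DR86} and \cite{SS13}.

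In Section \ref{s:construction}, we write central operators as integrals over $NA$ of conjugates of convolution operators. Such an integral is a pairing of two square functions. The difficulty is that the natural integrands, such as $K$-finite matrix coefficients, do not come with cancellation in the required form. We create it by applying polynomials in $\fa$ that annihilate Jacquet modules. For discrete series, this multiplies the integral by a nonzero constant. For spherical principal series, the integrand becomes a total derivative on $A$, whose boundary term is a scalar.

In Section \ref{s:rigidity}, we prove Theorem \ref{th:main}(2). As in \cite{Fef71}, the starting point is the vector-valued extension of a bounded operator. For $p\geq4$, it prevents a central multiplier from carrying a function supported in $BN$ to one that is nonzero on the boundary of $BN$.

Appendix \ref{app} proves an integrability lemma on $N$, which is needed in Subsection \ref{ss:proof}.

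\subsection{Notation and conventions}

The standard facts below can be found in \cite{GV88} and \cite{Wal88}.

\begin{itemize}
\item Let $M$ be the centralizer of $A$ in $K$, with neutral component $M^0$. Put $B=\bar NMA$, $S=NA$, and $\Omega=BN$. For $b=\bar nma$ and $\lambda\in\fa_\C^*$, put $b^\lambda=a^\lambda$. Left and right translations are $L(g)f(g')=f(g^{-1}g')$ and $R(g)f(g')=f(g'g)$. Enveloping algebras are taken over $\R$.

\item Let $\alpha_1,\dots,\alpha_r$ be the simple restricted roots, $H_1,\dots,H_r$ the dual basis of $\fa$, and $2\rho$ the sum of the roots in $\fn$ with multiplicities. The spaces $\fg_{\alpha_i}$ generate $\fn$. The ideal of $\fn$ generated by $\fg_{\alpha_i}$ is $\fn_i=\sum_{\alpha(H_i)>0}\fg_\alpha$. Put $N_i=\exp\fn_i$ and $N_{\alpha_i}=\exp(\fg_{\alpha_i}+\fg_{2\alpha_i})$.

\item We give $\fg$ the inner product defined by the Cartan involution, and write $\|g\|$ for the Hilbert--Schmidt norm of $\Ad(g)$. If $\dim\fg_{\alpha_i}>1$, then $M^0$ is transitive on the unit sphere of $\fg_{\alpha_i}$. For $x\in N$, let $x_i$ be the component of $\log x$ in $\fg_{\alpha_i}$, and put $|x|_\ab=\max_i|x_i|$.

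\item Put $h_\lambda(\bar nak)=a^{-\rho-\lambda}$ and $h=h_0$. For $x\in N$, we have $h(x)\leq1$ and $\|x\|\leq Ch(x)^{-C}$. Moreover, $\int_Nh^{1+t}<\infty$ for every $t>0$. If $g\in Bk$ with $k\in K$, then
\begin{equation}\label{eq:cocycle}
h(gg')=h(g)h(kg')\leq C\|g'\|^Ch(g).
\end{equation}

\item Compact groups have mass $1$. We normalize measures so that $\int_Nh^2=1$ and $dg=d_lb\,dk=d_lb\,dx$, where $d_lb=a^{2\rho}d\bar n\,dm\,da$ is a left Haar measure. Put $db=b^{-\rho}d_lb$. On $S$, we use the left Haar measure $ds=a^{-2\rho}dn\,da$ for $s=na$.

\item Put $\Xi(g)=\int_Kh(kg)\,dk$. We have $\Xi(g)\leq C\|g\|^{-\epsilon}$, and $\int_G\Xi(g)^2\|g\|^{-\delta}dg<\infty$ for every $\delta>0$. Translation by elements of a compact set changes $\Xi$ by bounded factors. For a bi-$K$-invariant function $F\geq0$ and $x\in N$,
\begin{equation}\label{eq:integrals}
\int_BF(bx)\,d_lb=h(x)^2\int_GF,\qquad \int_BF(bx)\,db=h(x)\int_GF\,\Xi.
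\end{equation}

\item The letters $C$, $\epsilon$, and $l$ denote positive constants that may change from line to line. In Section \ref{s:square}, they depend only on $G$ unless stated otherwise.
\end{itemize}

\section{A square function on the open Bruhat cell}\label{s:square}

This section contains the main analytic estimate, which we state in Subsection \ref{ss:statement}. Subsection \ref{ss:nilpotent} gives two lemmas on nilpotent groups, and Subsection \ref{ss:L2} deduces from them the saving on $L^2$. We introduce Littlewood--Paley operators in Subsection \ref{ss:LP} and complete the proof in Subsection \ref{ss:proof}.

\subsection{Statement of the estimate}\label{ss:statement}

Define a nonnegative function on $\Omega$ by
\[
\ell(bx)=\log\|bx\|-\log h(x).
\]
It is invariant under conjugation by $M$, and $\ell(bx)\leq k$ implies $\|b\|,\|x\|\leq Ce^{Ck}$. By \eqref{eq:cocycle}, every derivative $L(D)R(D')\ell$ of positive order, with $D$ and $D'$ monomials in $\fa$ and $\fs$ respectively, is bounded.

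\begin{definition}
Let $\delta>0$.
\begin{enumerate}
\item Let $\cC_\delta$ be the Fr\'echet space of $f\in C^\infty(G)$ such that $L(D)R(D')f(g)$ is $O(\Xi(g)\|g\|^{-\delta})$ for all $D,D'\in U(\fg)$.
\item Let $\cB_\delta$ be the Fr\'echet space of $f\in C^\infty(\Omega)$ such that $L(D)R(D')f(g)$ is $O((1+\ell(g))\Xi(g)\|g\|^{-\delta})$ for all $D\in U(\fa)$ and $D'\in U(\fs)$.
\item For $\beta\in\mathbb Z_{\geq0}^r$, let $U_\beta\subseteq U(\fn)$ be the subspace of weight $\sum\beta_i\alpha_i$. Let $J$ be the sum of those $U_\beta$ for which $\beta_i\geq1$ for every $i$.
\end{enumerate}
\end{definition}

By \eqref{eq:integrals}, we have $\cC_\delta\subseteq\cB_\delta\subseteq L^2(G)$. For $\psi,F\in L^2(G)$, the integral \eqref{eq:theta} converges at every point of $\Omega$ and is bounded by $\|\psi\|_2\|F\|_2$. For an operator $T$ on functions on $\Omega$ and $a\in A$, put $T^a=R(a)TR(a)^{-1}$. Thus,
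\[
\Theta(\psi)^aF(bx)=\int_G\psi(g)F(baga^{-1}x)\,dg.
\]

\begin{theorem}\label{th:square}
For every $\delta>0$, there exists $\varepsilon>0$ with the following property. For $|1/p-1/2|<\varepsilon$ and $u\in J$, there is a continuous seminorm $\nu$ on $\cB_\delta$ such that
\[
\Big\|\Big(\int_A|\Theta(R(u)f)^aF|^2\,da\Big)^{1/2}\Big\|_p\leq\nu(f)\|F\|_p
\]
for all $f\in\cB_\delta$ and $F\in L^2(G)\cap L^p(G)$.
\end{theorem}

\subsection{Preliminaries on nilpotent groups}\label{ss:nilpotent}

The first lemma is a form of the estimate of Ricci and Stein \cite{RS88}. We include the proof because we need uniformity in the elements $X_j$.

\begin{lemma}\label{le:RS}
Fix a connected Lie group $\mathcal P$, a compact subset $\mathcal P_0$, an integer $s\geq1$, and real analytic functions $\varphi_1,\dots,\varphi_d\colon\mathcal P\to\R$ of which no nontrivial linear combination is constant. There exist $C,\epsilon>0$, depending only on these data, such that
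\[
\Big\|\Big(\tau\big(\exp\textstyle\sum_jy_jX_j\big)-1\Big)\displaystyle\int_{\mathcal P}\chi(t)\,\tau\big(\exp\textstyle\sum_j\varphi_j(t)X_j\big)\,dt\Big\|\leq C\|\chi\|_{C^1}|y|^\epsilon
\]
for every unitary representation $\tau$ of a nilpotent Lie group of step at most $s$, all elements $X_1,\dots,X_d$ of its Lie algebra, all $y\in\R^d$, and all $\chi\in C^1(\mathcal P)$ supported in $\mathcal P_0$.
\end{lemma}

\begin{proof}
After pulling back $\tau$, we may assume that the group is simply connected and that its Lie algebra $\mathfrak f$ is free nilpotent of step $s$ on $X_1,\dots,X_d$. We may also assume $\|\chi\|_{C^1}\leq1$ and $0<|y|\leq1$. Put $\gamma(t)=\exp\sum\varphi_j(t)X_j$. For a word $\mathbf t=(t_1,\dots,t_{2n})$, put
\[
\Gamma(\mathbf t)=\gamma(t_1)\gamma(t_2)^{-1}\cdots\gamma(t_{2n-1})\gamma(t_{2n})^{-1}.
\]

We first show that $\Gamma$ is a submersion at some word. Let $V(\mathbf t)\subseteq\mathfrak f$ be the image of $d\Gamma\cdot\Gamma^{-1}$ at $\mathbf t$. Under concatenation,
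\[
V(\mathbf t\mathbf t')=V(\mathbf t)+\Ad(\Gamma(\mathbf t))V(\mathbf t').
\]
Choose $\mathbf t$ with $V=V(\mathbf t)$ of maximal dimension. By appending the reversed word, we may assume $\Gamma(\mathbf t)=1$. Maximality then gives $V(\mathbf t')\subseteq V$ for every word $\mathbf t'$. Applying this to $\mathbf t'\mathbf t$, we see that $\Ad(\Gamma(\mathbf t'))$ preserves $V$. Differentiation at $\mathbf t'=\mathbf t$ gives $[V,V]\subseteq V$. By the hypothesis on the $\varphi_j$, the subalgebra $V$ maps onto $\mathfrak f/[\mathfrak f,\mathfrak f]$. Hence $V=\mathfrak f$.

Let $2n$ be the length of this word. The analytic function $\jmath=\det(d\Gamma\,d\Gamma^*)$ on $\mathcal P^{2n}$, formed with invariant metrics, is nonzero. Therefore the set $\{\jmath\leq2\eta\}\cap\mathcal P_0^{2n}$ has measure $O(\eta^c)$ for some $c>0$. Write $I$ for the integral in the lemma and $Y=\sum y_jX_j$. Then $(II^*)^n$ is the integral of $\tau(\Gamma(\mathbf t))$ against a $C^1$ amplitude. Split it as $I'+I''$ by a smooth cutoff in $\jmath/\eta$, where $0<\eta\leq1$, so that the two amplitudes are supported in $\{\jmath\leq2\eta\}$ and $\{\jmath\geq\eta\}$. Then $\|I'\|\leq C\eta^c$.

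On the second set, the right-invariant vector field $Y$ has the lift $d\Gamma^*(d\Gamma\,d\Gamma^*)^{-1}Y$, of $C^1$ norm at most $C|y|\eta^{-2}$. Integration by parts gives $\|d\tau(Y)I''\|\leq C|y|\eta^{-2}$. Taking $\eta=|y|^{1/3}$, we obtain
\[
\|(\tau(\exp Y)-1)(II^*)^n\|\leq C(|y|^{c/3}+|y|^{1/3}).
\]
The lemma now follows from $\|I^*\xi\|\leq\|(II^*)^n\xi\|^{1/2n}\|\xi\|^{1-1/2n}$, applied to the image of a unit vector under $(\tau(\exp Y)-1)^*$.
\end{proof}

Let $\cS_0$ be the space of Schwartz functions on $N$ whose integral over every coset of every $N_i$ vanishes. Since the $N_i$ are normal, $\cS_0$ is stable under translations and inversion. Put
\[
\|\zeta\|_{(l)}=\sum_{|\gamma|\leq l}\sup_{X\in\fn}(1+|X|)^l\,|\partial^\gamma(\zeta\circ\exp)(X)|.
\]
Fix an even smooth probability density $\chi$ supported in $[-1,1]$. For a unitary representation $\tau$ of $N$ and $X\in\fn$, define the self-adjoint contraction
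\[
\sE(X)=\int_\R\chi(t)\tau(\exp tX)\,dt.
\]
The next lemma says that a long average in a simple root direction nearly annihilates $\cS_0$.

\begin{lemma}\label{le:average}
For every unitary representation $\tau$ of $N$, every $\zeta\in\cS_0$, every nonzero $X\in\fg_{\alpha_i}$, and every vector $\xi$,
\[
\int_{M^0}\|\sE(\Ad(m)X)\tau(\zeta)^*\xi\|\,dm\leq C\|\zeta\|_{(l)}|X|^{-\epsilon}\|\xi\|.
\]
The same holds for $\zeta\in C_c^l(N)$ with vanishing integrals over the cosets of every $N_j$.
\end{lemma}

\begin{proof}
The last assertion follows from the first by mollification. We may assume $|X|\geq1$. Fix a probability density $\chi_0\in C_c^\infty(N)$ and put
\[
\Upsilon=\int_N\int_{M^0}\chi_0(n)\,\sE(\Ad(nm)X)^2\,dm\,dn.
\]
This operator depends on $X$ only through $i$ and $|X|$, so we may take $X=|X|X_0$ for a fixed unit vector $X_0$. For a basis $Y_j$ of $\fn_i$, write $t\Ad(nm)X_0=\sum_j\varphi_j(t,n,m)Y_j$. The vectors $\Ad(nm)X_0$ span $\fn_i$, so no nontrivial combination of the $\varphi_j$ is constant. Lemma \ref{le:RS}, with $\mathcal P=\R\times N\times M^0$ and $X_j=|X|Y_j$, gives
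\begin{equation}\label{eq:upsilon}
\|(\tau(\exp Y)-1)\Upsilon\|\leq C(|Y|/|X|)^\epsilon,\qquad Y\in\fn_i.
\end{equation}

Let $\zeta'$ be any Schwartz function, and let $\zeta''(n)$ be the supremum of $|\zeta'|$ on $n\cdot\operatorname{supp}\chi_0$. By the Cauchy--Schwarz inequality,
\begin{align*}
\int_{M^0}\|\sE(\Ad(m)X)\tau(\zeta')^*\xi\|^2dm
&\leq\|\zeta'\|_1\int_N\int_{M^0}|\zeta'(n)|\,\|\sE(\Ad(nm)X)\xi\|^2dm\,dn\\
&\leq\|\zeta'\|_1\int_N\zeta''(n)\langle\Upsilon\tau(n)^{-1}\xi,\tau(n)^{-1}\xi\rangle\,dn.
\end{align*}
Replace $\xi$ by $(\tau(\exp tY_j)-1)^*\xi$ with $0<t\leq1$. The vector $\Ad(n^{-1})Y_j$ lies in $\fn_i$ and grows polynomially in $n$. By \eqref{eq:upsilon}, the right side is then at most $C\|\zeta'\|_{(l)}^2|X|^{-\epsilon}\|\xi\|^2$. On the other hand,
\[
\tau(Y_j*\zeta')=t^{-1}(\tau(\exp tY_j)-1)\tau(\zeta')+O(t\|\zeta'\|_{(l)}).
\]
Taking $t=|X|^{-\epsilon/4}$ bounds the integral in the lemma, for $\zeta=Y_j*\zeta'$, by $C\|\zeta'\|_{(l)}|X|^{-\epsilon/4}\|\xi\|$.

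Finally, every $\zeta\in\cS_0$ has the form $\sum_jY_j*\zeta_j'$, with Schwartz functions $\zeta'_j$ depending continuously and linearly on $\zeta$. Indeed, in exponential coordinates on the cosets of $N_i$, it is the divergence of a Schwartz vector field, and the coordinate vector fields are combinations of the $Y_j$ with polynomial coefficients.
\end{proof}

\subsection{An estimate on $L^2$}\label{ss:L2}

Define a unitary representation of $B\times N$ on $L^2(G)$ by
\[
\Lambda(b,x)F(b'x')=b^\rho F(b'b\,x^{-1}x').
\]
It is equivalent to the regular representation, and $\Lambda(b,x)^a=\Lambda(aba^{-1},axa^{-1})$. For $f\in C_c(\Omega)$, we have
\begin{equation}\label{eq:convolution}
\Theta(f)=\int_B\int_Nf(bx)\Lambda(b,x^{-1})\,dx\,db.
\end{equation}
We identify $N$ with $1\times N$, and use $\Lambda$ to define $\sE(X)$ from now on. Note that $\Theta(R(n)f)=\Lambda(n)\Theta(f)$ for $n\in N$.

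For $f\in C^1(\Omega)$, let $f^\sharp(g)$ be the supremum over $m\in M$ of the $C^1$ norm of the function $H\mapsto f(e^Hm\,g\,m^{-1}e^{-H})$ on the unit ball of $\fa$.

\begin{proposition}\label{pr:L2}
For every $u\in J$, there are finitely many $D_j\in U(\fn)$ such that
\[
\|\Theta(R(u)f)\|_{2\to2}\leq\sum_j\int_B\int_N(R(D_j)f)^\sharp(bx)\,(1+|x|_\ab)^{-\epsilon}\,dx\,db
\]
for every $f\in C_c^\infty(\Omega)$. The exponent $\epsilon$ does not depend on $u$.
\end{proposition}

\begin{proof}
A parametrix for an elliptic element $D\in U(\fn)$ of high order expresses the Dirac measure on $N$ as $\zeta_1*D+\zeta_2$, with $\zeta_1,\zeta_2\in C_c^{l+\deg u}(N)$. Hence
\[
\Theta(R(u)f)=\Lambda(u*\zeta_1)\Theta(R(D)f)+\Lambda(u*\zeta_2)\Theta(f).
\]
The image of $u$ in each $U(\fn/\fn_i)$ is zero, so Lemma \ref{le:average} applies to $\zeta=u*\zeta_j$. It suffices to prove that for $\xi=\Lambda(\zeta)^*\xi_0$ with $\|\xi_0\|=1$,
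\begin{equation}\label{eq:L2}
\|\Theta(f)^*\xi\|\leq C\|\zeta\|_{(l)}\int_B\int_Nf^\sharp(bx)(1+|x|_\ab)^{-\epsilon}\,dx\,db.
\end{equation}

The measure $dx\,db=b^{-\rho}dg$ is invariant under conjugation by $MA$. We may therefore average the integrand of \eqref{eq:convolution} over conjugation by $e^Hm$, with $m\in M^0$ and with $H$ distributed according to a smooth probability density $\chi_1$ supported in the unit ball of $\fa$. Write $g=\bar nyx$ with $y\in MA$. Since $A$ centralizes $y$, the average over $H$ at $g$ is $I_g\Lambda(y,1)$, where
\[
I_g=\int_\fa\chi_1(H)f(e^Hge^{-H})\,\Lambda\Big(\exp\sum_\alpha e^{\alpha(H)}X_\alpha\Big)\,dH.
\]
Here $\sum_\alpha X_\alpha$ is the root decomposition of $\log(\bar n,x^{-1})$ in the Lie algebra of the direct product $\bar N\times N$. Thus,
\begin{equation}\label{eq:averaged}
\|\Theta(f)^*\xi\|\leq\int_B\int_N\int_{M^0}\|I_{mbxm^{-1}}^*\xi\|\,dm\,dx\,db.
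\end{equation}

We have $\|I_g\|\leq f^\sharp(g)$, which suffices where $|x|_\ab\leq1$. Suppose that $|x|_\ab=|x_i|>1$, and put $X=|x_i|^{-1/2}x_i$. The functions $1$ and $e^\alpha$ on $\fa$ are linearly independent, and $X_{\alpha_i}=-x_i$. Lemma \ref{le:RS} therefore gives $\|(\sE(X)-1)I_g\|\leq Cf^\sharp(g)|x_i|^{-\epsilon}$. Conjugating $g$ by $m$ replaces $X$ by $\Ad(m)X$ and preserves $f^\sharp$. Hence
\[
\|I_{mgm^{-1}}^*\xi\|\leq Cf^\sharp(g)\big(|x_i|^{-\epsilon}\|\xi\|+\|\sE(\Ad(m)X)\xi\|\big).
\]
Insert this in \eqref{eq:averaged} and apply Lemma \ref{le:average}, noting that $|X|=|x_i|^{1/2}$. This proves \eqref{eq:L2}.
\end{proof}

\subsection{Littlewood--Paley operators}\label{ss:LP}

Let $\cL_i=-\sum_Xd\Lambda(X)^2$, where $X$ runs over an orthonormal basis of $\fg_{\alpha_i}$. This is the sub-Laplacian of the stratified group $N_{\alpha_i}$, acting along its orbits in $\Omega$. Its heat kernel is a Schwartz function on $N_{\alpha_i}$ \cite[Chapter~1]{FS82}. Put
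\[
\Delta_{i,t}=e^{2t}\cL_i\exp(-e^{2t}\cL_i),\qquad\Delta=\Delta_{r,0}\cdots\Delta_{1,0}.
\]
For $a=\exp\sum t_iH_i$, we have $\Delta^a=\Delta_{r,t_r}\cdots\Delta_{1,t_1}$. The spectral theorem gives $\int_\R\Delta_{i,t}^2\,dt=1/8$. Integrating successively in $t_r,\dots,t_1$, we obtain the weak identity
\begin{equation}\label{eq:calderon}
\int_A(\Delta^a)^*\Delta^a\,da=8^{-r}.
\end{equation}
By the Littlewood--Paley inequality for symmetric diffusion semigroups \cite[Chapter~IV]{Ste70}, the map $F\mapsto(\Delta_{i,t}F)_t$ is bounded from $L^q(G)$ to $L^q(G;L^2(\R))$ for $1<q<\infty$. It extends to Hilbert-valued functions by the Khintchine--Kahane inequality. Iteration shows that
\begin{equation}\label{eq:LP}
F\mapsto(\Delta^aF)_a\quad\text{is bounded from $L^q(G)$ to $L^q(G;L^2(A))$}.
\end{equation}

\begin{lemma}\label{le:orthogonal}
For $\zeta\in\cS_0$ and $a\in A$, we have
\[
\|\Lambda(\zeta)(\Delta^a)^*\|_{2\to2}\leq C\|\zeta\|_{(l)}e^{-\epsilon|\log a|}.
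\]
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq:one}
\|\Lambda(\zeta)\Delta_{i,t}\|\leq C\|\zeta\|_{(l)}e^{-\epsilon|t|}.
\end{equation}
For $t\leq0$, this follows by moving $\cL_i$ onto $\zeta$. For $t>0$ and $X\in\fg_{\alpha_i}$, we have
\[
\|(1-\sE(X))\Delta_{i,t}\|\leq|X|\,\|\cL_i^{1/2}\Delta_{i,t}\|\leq|X|e^{-t}.
\]
Hence, for every $m\in M^0$,
\[
\|\Delta_{i,t}\Lambda(\zeta)^*\xi\|\leq|X|e^{-t}\|\zeta\|_1\|\xi\|+\|\sE(\Ad(m)X)\Lambda(\zeta)^*\xi\|.
\]
Take $|X|=e^{t/2}$, integrate in $m$, and use Lemma \ref{le:average}. This proves the claim.

Now $\Lambda(\zeta)\Delta_{1,t_1}\cdots\Delta_{i-1,t_{i-1}}=\Lambda(\zeta')$, where $\zeta'$ is the convolution of $\zeta$ with dilates of fixed measures having moments of all orders. Thus $\zeta'\in\cS_0$, and each of its seminorms is bounded by a seminorm of $\zeta$ times a power of $\exp\sum_{j<i}|t_j|$. The remaining factors of $(\Delta^a)^*$ are contractions, so \eqref{eq:one} gives
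\[
\|\Lambda(\zeta)(\Delta^a)^*\|\leq C\|\zeta\|_{(l)}\exp\Big(C\sum_{j<i}|t_j|-\epsilon|t_i|\Big),\qquad1\leq i\leq r.
\]
Take the geometric mean of these bounds with weights proportional to $\theta^i$. For $\theta>0$ small, every $|t_j|$ has a negative coefficient in the result.
\end{proof}

\begin{lemma}\label{le:maximal}
Let $\kappa$ be a function on $\bar N\times N$ or on $N_{\alpha_i}$ with $|\kappa(\exp X)|\leq(1+|X|)^{-l}$, where $l$ is sufficiently large. For $1<q<\infty$, the operator $(F_a)_a\mapsto(\Lambda(\kappa)^aF_a)_a$ is bounded on $L^q(G;L^2(A))$, uniformly in $\kappa$.
\end{lemma}

\begin{proof}
Take a basis $X_1,\dots,X_d$ of root vectors, ordered by absolute height. The coordinates $\exp(t_1X_1)\cdots\exp(t_dX_d)$ are related to exponential coordinates by a measure-preserving polynomial map with polynomial inverse. In them, $|\kappa|\leq C\prod_j(1+t_j^2)^{-1}$ when $l$ is large. Conjugation by $a$ only rescales each $X_j$. Therefore
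\[
|\Lambda(\kappa)^aF|\leq C\,\mathcal M_1\cdots\mathcal M_d|F|,
\]
where $\mathcal M_j$ is the Hardy--Littlewood maximal operator along the flow of $X_j$. This flow is translation on the first factor of a product decomposition $\Omega\simeq\R\times\Omega_j$ of measure spaces. By the Fefferman--Stein inequality \cite{FS71}, each $\mathcal M_j$ is bounded on $L^q(G;L^2(A))$.
\end{proof}

\subsection{Proof of Theorem \ref{th:square}}\label{ss:proof}

Throughout, $\nu$ denotes a continuous seminorm on $\cB_\delta$, which may depend on $u$ and $p$ and change from line to line. Choose $\theta\in C_c^\infty((-1,1))$ whose integer translates sum to $1$. For $k\geq0$, put
\[
f_k=\theta(\ell-k)f,\qquad\psi_k=R(u)f_k.
\]
Since the derivatives of $\ell$ are bounded, the maps $f\mapsto f_k$ are equicontinuous on $\cB_\delta$, and $\sum_k\psi_k=R(u)f$ in $L^2(G)$.

First, we prove decay in $k$. For $D\in U(\fn)$, the function $(R(D)f_k)^\sharp$ is supported in $\{\ell\geq k-C\}$ and bounded by $\nu(f)(1+k)\Xi(g)\|g\|^{-\delta}$. Thus, for $\eta>0$,
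\[
(R(D)f_k)^\sharp(bx)\leq\nu(f)e^{-\eta k/2}\,\Xi(bx)\|bx\|^{\eta-\delta}h(x)^{-\eta}.
\]
By Proposition \ref{pr:L2} and \eqref{eq:integrals},
\begin{equation}\label{eq:decay}
\|\Theta(\psi_k)\|_{2\to2}\leq\nu(f)e^{-\eta k/2}\int_G\Xi(g)^2\|g\|^{\eta-\delta}dg\int_N\frac{h(x)^{1-\eta}}{(1+|x|_\ab)^\epsilon}\,dx.
\end{equation}
By Lemma \ref{le:integrable}, we can fix $\eta>0$, depending only on $G$ and $\delta$, such that both integrals converge.

Second, we prove almost orthogonality. For $b\in B$, the function $\zeta_b(x)=\psi_k(bx^{-1})$ lies in $\cS_0$ because $u\in J$. It satisfies $\|\zeta_b\|_{(l)}\leq\nu(f)e^{Ck}$ and vanishes unless $\|b\|\leq Ce^{Ck}$. Since $\Theta(\psi_k)=\int_B\Lambda(b,1)\Lambda(\zeta_b)\,db$, Lemma \ref{le:orthogonal} gives
\[
\|\Theta(\psi_k)(\Delta^c)^*\|_{2\to2}\leq\nu(f)e^{Ck-\epsilon|\log c|},\qquad c\in A.
\]
A weighted geometric mean of this bound and \eqref{eq:decay} yields
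\begin{equation}\label{eq:gain}
\|\Theta(\psi_k)(\Delta^c)^*\|_{2\to2}\leq\nu(f)e^{-\eta'(k+|\log c|)}
\end{equation}
for some $\eta'>0$ depending only on $G$ and $\delta$.

Third, we interpolate. Put
\[
\mathsf G_{k,c}F=\big(\Theta(\psi_k)^a(\Delta^{ac})^*\Delta^{ac}F\big)_{a\in A}.
\]
By \eqref{eq:calderon}, the norm of $\mathsf G_{k,c}\colon L^2(G)\to L^2(G;L^2(A))$ is bounded by the right side of \eqref{eq:gain}. For $q\in\{4/3,4\}$, we claim that
\begin{equation}\label{eq:loss}
\|\mathsf G_{k,c}\|_{L^q(G)\to L^q(G;L^2(A))}\leq\nu(f)e^{Ck}.
\end{equation}
The factor $\Delta^{ac}$ is controlled by \eqref{eq:LP}, and the factor $(\Delta^{ac})^*$ by $r$ applications of Lemma \ref{le:maximal}. Both bounds are independent of $c$. For the remaining factor, write
\[
\Theta(\psi_k)^a=\int_{MA}\Lambda(\kappa_y)^a\Lambda(y,1)\,y^\rho\,dy,\qquad\kappa_y(\bar n,x)=\psi_k(\bar nyx^{-1}).
\]
On the support of the integrand, $\|\bar n\|$, $\|y\|$, and $\|x\|$ are at most $Ce^{Ck}$. The operator $\Lambda(y,1)$ is independent of $a$, and has norm at most $Ce^{Ck}$ on $L^q(G;L^2(A))$. Lemma \ref{le:maximal} now gives \eqref{eq:loss}.

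By the Riesz--Thorin theorem, there exists $\varepsilon>0$, depending only on $G$ and $\delta$, such that $\mathsf G_{k,c}$ has norm at most $\nu(f)e^{-\eta'(k+|\log c|)/2}$ from $L^p(G)$ to $L^p(G;L^2(A))$ for $|1/p-1/2|<\varepsilon$. By \eqref{eq:calderon}, we have $(\Theta(\psi_k)^aF)_a=8^r\int_A\mathsf G_{k,c}F\,dc$. Therefore
\begin{equation}\label{eq:pieces}
\|(\Theta(\psi_k)^aF)_a\|_{L^p(G;L^2(A))}\leq\nu(f)e^{-\eta'k/2}\|F\|_p.
\end{equation}
The series $\sum_k\Theta(\psi_k)^aF$ converges pointwise to $\Theta(R(u)f)^aF$. Summing \eqref{eq:pieces} proves the theorem. \qed

\medskip

We record a consequence for later use. For a continuous function $v$ on $N$ and $\xi\in C_c(N)$, put
\[
\cW(v,\xi)(n,a)=\int_Nv(x)\,\xi(axa^{-1}n)\,dx.
\]

\begin{corollary}\label{co:scalar}
Let $u\in J$ and let $\lambda$ be imaginary. For $f\in\cB_\delta$, put $v(x)=\int_B(R(u)f)(bx)\,b^\lambda\,db$. Then
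\[
\|\cW(v,\xi)\|_{L^2(N\times A,\,dn\,da)}\leq\nu(f)\|\xi\|_2.
\]
\end{corollary}

\begin{proof}
For a compact set $A_0\subseteq A$, the operator $\int_{A_0}(\Theta(\psi_k)^a)^*\Theta(\psi_k)^a\,da$ is the image under $\Lambda$ of an element of $C_c(B\times N)$. By \eqref{eq:pieces}, its norm is at most $\nu(f)^2e^{-\eta'k}$. As $B\times N$ is amenable, the same bound holds in every unitary representation. Apply it to the representation on $L^2(N)$ given by $((b,x)\xi)(n)=b^\lambda\xi(x^{-1}n)$. Then let $A_0$ exhaust $A$, take square roots, and sum over $k$.
\end{proof}

\section{Construction of central multipliers}\label{s:construction}

In Subsection \ref{ss:averages}, we turn Theorem \ref{th:square} into a boundedness criterion. Subsection \ref{ss:cancellation} gives an algebraic lemma that makes the criterion applicable. Theorems \ref{th:discrete} and \ref{th:spherical} are proved in Subsections \ref{ss:discrete} and \ref{ss:spherical}.

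\subsection{Averages over $S$}\label{ss:averages}

Let $\cC_\delta^J$ be the linear span of the functions $R(u)f$ with $u\in J$ and $f\in\cC_\delta$. Recall that convolution by a bi-$K$-invariant function $F\geq0$ has norm $\int_GF\Xi$ on $L^2(G)$ \cite{Her70}. Hence $\cC_\delta$ is contained in the reduced $C^*$-algebra of $G$, and acts on every tempered unitary representation.

\begin{proposition}\label{pr:criterion}
Let $\psi,\psi'\in\cC_\delta^J$. For every tempered unitary representation $\pi$, the integral
\[
\langle T^\pi(\psi,\psi')\xi',\xi\rangle=\int_S\langle\pi(\psi')\pi(s^{-1})\xi',\pi(\psi)\pi(s^{-1})\xi\rangle\,ds
\]
converges absolutely and defines a bounded operator $T^\pi(\psi,\psi')$. Its formation commutes with direct integrals. For the right regular representation $R$, it is bounded on $L^p(G)$ for all $p$ in the range of Theorem \ref{th:square}.
\end{proposition}

\begin{proof}
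For $F\in L^2(G)$, $s=n^{-1}a$, $b\in B$, and $k\in K$, we have
\[
(R(\psi)R(s^{-1})F)(bk)=\int_G\psi(g)F(bkga^{-1}n)\,dg=\Theta(L(k)\psi)^aF(ba^{-1}n).
\]
In an integral against $d_lb$, the substitution $b\mapsto ba$ produces the factor $a^{2\rho}$, which cancels the factor $a^{-2\rho}$ in $ds$. Consequently,
\begin{multline*}
\int_S\langle R(\psi')R(s^{-1})F',R(\psi)R(s^{-1})F\rangle\,ds\\
=\int_K\int_A\langle\Theta(L(k)\psi')^aF',\Theta(L(k)\psi)^aF\rangle\,da\,dk.
\end{multline*}
This holds first for $(\psi',F')=(\psi,F)$ by positivity. Both sides are then finite by Theorem \ref{th:square}, since the operators $L(k)$ commute with $R(u)$ and are equicontinuous on $\cC_\delta$. The general case follows by Fubini's theorem. The Cauchy--Schwarz inequality on $A$, H\"older's inequality on $G$, and Theorem \ref{th:square} bound the right side by a constant times $\|F'\|_p\|F\|_{p'}$.

In particular, the integrals of $R(s)R(\psi)^*R(\psi)R(s)^{-1}$ over compact subsets of $S$ are uniformly bounded. They lie in the reduced $C^*$-algebra, so the same bound holds in $\pi$. The remaining assertions follow from the Cauchy--Schwarz inequality and Fubini's theorem.
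\end{proof}

For vectors $v,v'$ of $\pi$, define $\Pi(v,v')$ by
\[
\langle\Pi(v,v')\xi',\xi\rangle=\int_S\langle\pi(s)v,\xi\rangle\overline{\langle\pi(s)v',\xi'\rangle}\,ds,
\]
whenever this converges absolutely and defines a bounded operator. For finitely many $\psi_j,\psi'_j\in\cC_\delta^J$, we have
\begin{equation}\label{eq:rankone}
\sum_j\pi(\psi_j)^*\pi(\psi_j')=\langle\,\cdot\,,v'\rangle v\quad\Longrightarrow\quad\sum_jT^\pi(\psi_j,\psi_j')=\Pi(v,v').
\end{equation}

\subsection{Creation of cancellation}\label{ss:cancellation}

Let $\mathcal R$ be a commutative $\C$-algebra, and let $V,V'$ be modules over $U(\fs)\otimes_\R\mathcal R$. Let $\fs$ act diagonally on $\cV=V\otimes_{\mathcal R}V'$, and put $\cV_i=\fn_iV\otimes V'+V\otimes\fn_iV'$. Here and below, tensor products of submodules stand for their images in $\cV$. Fix an integer $d>r\max_{\alpha,i}\alpha(H_i)$.

\begin{lemma}\label{le:algebra}
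For every $i$, let $Q_i$ be a polynomial in $H_i\otimes1$ and $1\otimes H_i$, and let $P_i$ be a polynomial in one variable, both over $\mathcal R$. Suppose that $Q_i$ and $P_i(H_i)$ map $\cV$ into $\cV_i$. Then
\[
\cD=\prod_{i=1}^r\Big(Q_i\prod_{k=1}^{d-1}P_i(H_i-k)\Big)
\]
maps $\cV$ into $JV\otimes JV'+\fn\cV$.
\end{lemma}

\begin{proof}
For $\gamma\in\mathbb Z_{\geq0}^r$, let $\cV^\gamma$ be the sum of the spaces $(U_\beta\otimes U_{\beta'})\cV$ with $\beta+\beta'\geq\gamma$ in every coordinate. Each of these spaces is stable under $\fa\oplus\fa$. Let $e_i$ be the $i$-th coordinate vector, so that $\cV^{e_i}=\cV_i$.

Take $z\in U_\beta\otimes U_{\beta'}$. If $\beta_i+\beta_i'=0$, then $Q_iz=zQ_i$. If $\beta_i+\beta'_i=k$, then $P_i(H_i-k)z=zP_i(H_i)$. It follows that $Q_i$ when $\gamma_i=0$, and $P_i(H_i-k)$ when $\gamma_i=k$, map $\cV^\gamma$ into $\cV^{\gamma+e_i}$. The factors of $\cD$ commute, so $\cD\cV\subseteq\cV^{(d,\dots,d)}$.

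Next, we show that $U_\gamma\subseteq J^2$ if all $\gamma_i\geq d$. In a monomial of root vectors of weight $\gamma$, choose for each $i$ a factor lying in $\fn_i$. Move these at most $r$ factors to the front. Their product lies in $J$, and so does the product of the other factors by the choice of $d$. The reordering changes the monomial by shorter monomials of the same weight, so induction on the length applies.

Finally, let $u\mapsto\check u$ be the antipode of $U(\fn)$, which preserves weights. We have $v\otimes uv'\equiv\check uv\otimes v'$ modulo $\fn\cV$. Hence $\cV^{(d,\dots,d)}\subseteq J^2V\otimes V'+\fn\cV=JV\otimes JV'+\fn\cV$.
\end{proof}

\subsection{Discrete series}\label{ss:discrete}

Let $\pi$ be a discrete series representation of formal degree $d_\pi$, and let $V$ be its space of $K$-finite vectors. We use two known facts.
\begin{enumerate}
\item[(a)] There is $\delta>0$, depending only on $G$, such that all $K$-finite matrix coefficients of $\pi$ belong to $\cC_\delta$. Indeed, by \cite{TV72,Mil77}, they are bounded by $\Xi^{1+\kappa}$ times a polynomial in $\log\|g\|$, where $\kappa$ is a fixed positive multiple of the distance from the Harish-Chandra parameter to the root hyperplanes. This distance is bounded below, since the parameter is regular and its pairings with coroots have bounded denominators.
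\item[(b)] The element $H_i$ acts on $V/\fn_iV$ with a minimal polynomial whose roots have real part greater than $\rho(H_i)$. This is Casselman's criterion for square integrability, together with the admissibility and finite generation of $V/\fn_iV$ for the Levi subgroup; see \cite{Mil77} and \cite[Chapters~4 and~5]{Wal88}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{th:discrete}]
The measure $ds\,dk$ on $G=SK$ is a Haar measure. By Schur orthogonality and the Sobolev inequality on $K$, the operator $\Pi(v,v')$ is defined for all smooth vectors and is continuous in them. Regard $\Pi$ as a linear map on $\cV=V\otimes\overline V$. Differentiating its behavior under right translation on $S$, we find
\[
\Pi(\fn\cV)=0,\qquad\Pi(H\Phi)=2\rho(H)\Pi(\Phi)\quad(H\in\fa,\ \Phi\in\cV).
\]
Let $\Phi=\sum_jv_j\otimes\bar v_j$ for an orthonormal basis $v_j$ of a nonzero $K$-isotypic subspace. This tensor is $K$-invariant, so the integral defining $\Pi(\Phi)$ can be written as an integral over $G$. By Schur orthogonality, $\Pi(\Phi)$ is a nonzero scalar.

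Let $P_i$ be the minimal polynomial of $H_i$ on $\cV/\cV_i$. By (b), its roots have real part greater than $2\rho(H_i)$. Apply Lemma \ref{le:algebra} with $\mathcal R=\C$ and $Q_i=P_i(H_i)$. Then
\[
\Pi(\cD\Phi)=\prod_{i=1}^r\prod_{k=0}^{d-1}P_i(2\rho(H_i)-k)\cdot\Pi(\Phi)
\]
is again a nonzero scalar. Therefore there are finitely many $w_j,w'_j\in JV$ with $\sum_j\Pi(w_j,w_j')=1$.

Fix a unit vector $v_0\in V$, and put $\psi_v(g)=d_\pi\langle v_0,\pi(g)v\rangle$ for $v\in V$. We have $\psi_{uv}=R(u)\psi_v$, so (a) gives $\psi_v\in\cC_\delta^J$ for $v\in JV$. By Schur orthogonality, $\pi(\psi_v)=\langle\,\cdot\,,v\rangle v_0$, and $R(\psi_v)$ vanishes on the orthogonal complement of the $\pi$-isotypic subspace. By \eqref{eq:rankone},
\[
\mathsf P_\pi=\sum_jT^R(\psi_{w_j},\psi_{w'_j}).
\]
Proposition \ref{pr:criterion} completes the proof.
\end{proof}

\subsection{Spherical principal series}\label{ss:spherical}

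We realize $\pi_\lambda$ by right translation on functions with $v(bg)=b^{-\rho-\lambda}v(g)$. For imaginary $\lambda$, restriction to $N$ identifies its Hilbert space with $L^2(N)$, and $h_\lambda$ is a $K$-fixed unit vector. In this case $\pi_\lambda$ is irreducible, and the pairs $(\pi_\lambda,h_\lambda)$ and $(\pi_{w\lambda},h_{w\lambda})$ are unitarily equivalent for $w\in W$. When $\mathrm{Re}\,\lambda$ is strictly dominant, $\int_Nh_\lambda$ is Harish-Chandra's function $\mathbf c(\lambda)$. We also need the following facts.
\begin{enumerate}
\item[(c)] The function $\mathbf c$ is holomorphic and nonzero at regular imaginary points. The function $(\mathbf c(\lambda)\mathbf c(-\lambda))^{-1}$ is $W$-invariant, and is holomorphic with polynomial growth on some tube $|\mathrm{Re}\,\lambda|<\delta_0$. This follows from the Gindikin--Karpelevich formula \cite[Chapter~4]{GV88}.
\item[(d)] For every $\delta>0$, there is $\delta'>0$ such that every $\mu$ as in Theorem \ref{th:spherical} is the spherical transform of a bi-$K$-invariant $f\in\cC_{\delta'}$. That is, $\pi_\lambda(f)=\mu(\lambda)\langle\,\cdot\,,h_\lambda\rangle h_\lambda$ for imaginary $\lambda$. This is the Trombi--Varadarajan theorem \cite{TV71}, applied on a smaller tube.
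\end{enumerate}

The next lemma is a standard consequence of Harish-Chandra's description of $U(\fg)^K$.

\begin{lemma}\label{le:HC}
Put $p_i(\lambda;X)=\prod_{H\in WH_i}(X-\rho(H_i)+\lambda(H))$. Let $V$ be the module over $U(\fg)\otimes_\R\C[\fa_\C^*]$ generated by the family $(h_\lambda)_\lambda$. Then $p_i(\lambda;H_i)V\subseteq\fn_iV$.
\end{lemma}

\begin{proof}
Let $\mathfrak l$ be the centralizer of $H_i$ in $\fg$. Since $\fg=\fn_i+\mathfrak l+\fk$, it suffices to treat the generator $h_\lambda$. Let $D\mapsto D_\fa$ be the projection onto $U(\fa)$ along $\fn U(\fg)+U(\fg)\fk$. The map sending $D\in U(\fg)^K$ to the polynomial $D_\fa(\rho-\lambda)$ surjects onto the real $W$-invariant polynomials, and $Dh_\lambda=D_\fa(\rho-\lambda)h_\lambda$.

Choose $D_j\in U(\fg)^K$ with $p_i(\lambda;X)=\sum_jX^jD_{j,\fa}(\rho-\lambda)$, and put $Z=\sum_jH_i^jD_j$. Then $Zh_\lambda=p_i(\lambda;H_i)h_\lambda$, and $Z_\fa=0$ because $p_i(\lambda;(\rho-\lambda)(H_i))=0$. The class of $Z$ in
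\[
U(\fg)/(\fn_iU(\fg)+U(\fg)\fk)\simeq U(\mathfrak l)/U(\mathfrak l)(\fk\cap\mathfrak l)
\]
is invariant under the centralizer of $H_i$ in $K$. The Harish-Chandra homomorphism of the Levi subgroup is injective on such classes \cite[Chapter~2]{GV88}. Thus $Z\in\fn_iU(\fg)+U(\fg)\fk$, as required.
\end{proof}

Put
\[
\varpi_0(\lambda)=\prod_{i=1}^r\Bigg(\prod_{\substack{H\in WH_i\\H\neq H_i}}\big(-\lambda(H-H_i)^2\big)\prod_{k=1}^{d-1}\prod_{H,H'\in WH_i}\big(k+\lambda(H'-H)\big)\Bigg),
\]
and $\varpi(\lambda)=\sum_{w\in W}\varpi_0(w\lambda)$. For imaginary $\lambda$, the factors indexed by $(H,H')$ and $(H',H)$ are nonzero and complex conjugate. Hence $\varpi_0(\lambda)\geq0$, with strict inequality when $\mathrm{Im}\,\lambda$ is strictly dominant. Thus $\varpi$ is positive at every regular imaginary point.

\begin{proposition}\label{pr:reproducing}
There are finitely many elements $z_j,z_j'\in J\,U(\fg)$ and $W$-invariant polynomials $c_j$ such that, for every regular imaginary $\lambda$,
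\[
\sum_jc_j(\lambda)\,\Pi(z_jh_\lambda,z_j'h_\lambda)=\varpi(\lambda)\,\mathbf c(\lambda)\mathbf c(-\lambda).
\]
\end{proposition}

\begin{proof}
Take $\mathcal R=\C[\fa_\C^*\times\fa_\C^*]$, with variables $(\lambda,\lambda')$. Let $V$ and $V'$ be generated over $U(\fg)\otimes_\R\mathcal R$ by $h_\lambda$ and $h_{\lambda'}$. Let $q_i(\lambda;X)$ be $p_i(\lambda;X)$ with the factor $H=H_i$ omitted. Put
\begin{align*}
\partial_i&=H_i\otimes1+1\otimes H_i-(2\rho-\lambda-\lambda')(H_i),\\
Q_i&=\partial_i\cdot\big(q_i(\lambda;H_i)\otimes q_i(\lambda';H_i)\big),\\
P_i(X)&=\prod_{H,H'\in WH_i}\big(X-2\rho(H_i)+\lambda(H)+\lambda'(H')\big).
\end{align*}
We have $Q_i=p_i\otimes q_i+q_i\otimes p_i$. Also, $P_i$ is the characteristic polynomial of $X+Y$ on $\mathcal R[X,Y]/(p_i(\lambda;X),p_i(\lambda';Y))$. By Lemma \ref{le:HC} and the Cayley--Hamilton theorem, Lemma \ref{le:algebra} applies. It gives
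\begin{equation}\label{eq:congruence}
\cD(h_\lambda\otimes h_{\lambda'})\equiv\sum_jb_j(\lambda,\lambda')\,z_jh_\lambda\otimes z'_jh_{\lambda'}\pmod{\fn\cV}
\end{equation}
with $b_j\in\mathcal R$ and $z_j,z'_j\in J\,U(\fg)$. Write the left side as $\partial_1\cdots\partial_r\Psi$, where $\Psi$ is obtained by applying the other factors of $\cD$.

Fix a regular imaginary $\lambda_0$ and $\xi,\xi'\in C_c^\infty(N)$. Specialize to $\lambda=\lambda_0+t\rho$ and $\lambda'=-\lambda_0+t\rho$, with $0\leq t\leq1$. We will evaluate \eqref{eq:congruence} for $t>0$ and then let $t$ tend to $0$.

\emph{Step 1: continuity at $t=0$.} Let $z=uD$ with $u\in J$ and $D\in U(\fg)$. By \eqref{eq:cocycle}, we have $Dh_{\lambda_0+t\rho}=h^t\sum_nt^nv_n$ for finitely many smooth vectors $v_n$ of $\pi_{\lambda_0}$. Every such vector has the form $v_n(g)=\int_Bf_n(bg)b^{\lambda_0}db$ with $f_n\in C_c^\infty(G)$. Thus, for $x\in N$,
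\[
(zh_{\lambda_0+t\rho})(x)=\int_B(R(u)f^{(t)})(bx)\,b^{\lambda_0}db,\qquad f^{(t)}(bx)=h(x)^t\sum_nt^nf_n(bx).
\]
We have $0\leq1-h(x)^t\leq t\,\ell(bx)$, and the derivatives of positive order of $bx\mapsto h(x)^t$ that occur in the definition of $\cB_1$ are $O(t)$. Hence $f^{(t)}\to f^{(0)}$ in $\cB_1$. By Corollary \ref{co:scalar}, the function $\cW(z_jh_\lambda,\bar\xi)$ lies in $L^2(N\times A)$ and is continuous there at $t=0$. The same holds for $\cW(z_j'h_{\lambda'},\xi')$. Consequently,
\[
I(t)=\sum_jb_j(\lambda,\lambda')\int_A\int_N\cW(z_jh_\lambda,\bar\xi)\,\cW(z_j'h_{\lambda'},\xi')\,dn\,da
\]
converges absolutely and is continuous at $t=0$.

For a smooth vector $v$ of $\pi_{\lambda_0}$, a change of variables gives
\[
\langle\pi_{\lambda_0}(n^{-1}a)v,\xi\rangle=a^{\rho-\lambda_0}\cW(v,\bar\xi)(n,a).
\]
Also, $z'_jh_{-\lambda_0}$ is the complex conjugate of $z'_jh_{\lambda_0}$. Therefore
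\begin{equation}\label{eq:I0}
I(0)=\sum_jb_j(\lambda_0,-\lambda_0)\langle\Pi(z_jh_{\lambda_0},z'_jh_{\lambda_0})\xi',\xi\rangle.
\end{equation}
The operators $\Pi$ here are defined and bounded, by Corollary \ref{co:scalar} and the density of $C_c^\infty(N)$.

\emph{Step 2: evaluation for $t>0$.} Now all smooth vectors $v$ of $\pi_\lambda$ and $v'$ of $\pi_{\lambda'}$ are integrable on $N$. Put
\[
\cE_{v\otimes v'}(a)=\int_N\cW(v,\bar\xi)\,\cW(v',\xi')\,dn=\int_N\int_Nv(x)v'(y)\,\omega(ayx^{-1}a^{-1})\,dx\,dy,
\]
where $\omega(x)=\int_N\xi'(xn)\overline{\xi(n)}\,dn$ has compact support. Extend $\cE$ linearly. The last expression is invariant under simultaneous right translation of $v$ and $v'$ by $N$, so $\cE$ vanishes on $\fn\cV$. For $c\in A$, it also gives $\cE_{c\Phi}(a)=c^{2\rho-\lambda-\lambda'}\cE_\Phi(ac)$. In the coordinates $a=\exp\sum t_iH_i$, this implies $\cE_{\partial_i\Phi}=\partial\cE_\Phi/\partial t_i$. By \eqref{eq:congruence},
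\[
I(t)=\lim_{T\to\infty}\int_{[-T,T]^r}\frac{\partial^r\cE_\Psi}{\partial t_1\cdots\partial t_r}\,dt_1\cdots dt_r,
\]
where we normalize $da=dt_1\cdots dt_r$.

This integral is the alternating sum of $\cE_\Psi$ over the vertices of the cube. At a vertex with $t_i=T$, the $i$-th simple root coordinate of $ayx^{-1}a^{-1}$ is $e^T(y_i-x_i)$. Its contribution therefore tends to zero by dominated convergence. At the vertex $(-T,\dots,-T)$, the element $ayx^{-1}a^{-1}$ tends to $1$. Hence
\[
I(t)=(-1)^r\langle\xi',\xi\rangle\int_{N\times N}\Psi.
\]
Since $\int_NH_iv=(\rho-\lambda)(H_i)\int_Nv$, and similarly for $v'$, the last integral equals
\begin{multline*}
\mathbf c(\lambda)\mathbf c(\lambda')\prod_{i=1}^r\ \prod_{H\in WH_i\setminus\{H_i\}}\lambda(H-H_i)\lambda'(H-H_i)\\
\times\prod_{i=1}^r\prod_{k=1}^{d-1}\prod_{H,H'\in WH_i}\big(\lambda(H-H_i)+\lambda'(H'-H_i)-k\big).
\end{multline*}

\emph{Step 3: symmetrization.} Let $t\to0$ and compare with \eqref{eq:I0}. For every regular imaginary $\lambda$, we obtain
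\[
\sum_jb_j(\lambda,-\lambda)\,\Pi(z_jh_\lambda,z'_jh_\lambda)=\pm\,\varpi_0(\lambda)\,\mathbf c(\lambda)\mathbf c(-\lambda),
\]
with a sign independent of $\lambda$. Transport this identity at $w\lambda$ to $\pi_\lambda$ by the unitary equivalence of pairs, and sum over $w\in W$. The proposition follows with $c_j(\lambda)=\pm\sum_wb_j(w\lambda,-w\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:spherical}]
We may assume $\delta\leq\delta_0$. By (c) and (d), there are bi-$K$-invariant functions $f_j\in\cC_{\delta'}$ with spherical transforms
\[
\frac{c_j(\lambda)\mu(\lambda)}{\mathbf c(\lambda)\mathbf c(-\lambda)}.
\]
Left translation makes $\cC_{\delta'}$ a smooth Fr\'echet representation. By the Dixmier--Malliavin theorem \cite{DM78}, each $f_j$ is a finite sum $\sum_nf_{jn}^**f'_{jn}$, with $f_{jn}\in C_c^\infty(G)$ and $f'_{jn}\in\cC_{\delta'}$. Here $f^*(g)=\overline{f(g^{-1})}$. Put
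\[
\psi_{jn}=R(z_j)f_{jn},\qquad\psi'_{jn}=R(z'_j)f'_{jn},\qquad T=\sum_{j,n}T^R(\psi_{jn},\psi'_{jn}).
\]
These functions lie in $\cC_{\delta'}^J$. By Proposition \ref{pr:criterion}, $T$ is bounded on $L^p(G)$ for $p$ in a neighborhood of $2$ depending only on $G$ and $\delta$.

On the smooth vectors of any tempered representation $\pi$, we have
\[
\sum_n\pi(\psi_{jn})^*\pi(\psi'_{jn})=\pi(z_j)\pi(f_j)\pi(z'_j)^*.
\]
This vanishes if $\pi$ has no nonzero $K$-fixed vector. Thus $T$ vanishes on the orthogonal complement of the right translates of $L^2(G/K)$. For regular imaginary $\lambda$, \eqref{eq:rankone} and Proposition \ref{pr:reproducing} give $\sum_{j,n}T^{\pi_\lambda}(\psi_{jn},\psi'_{jn})=\varpi(\lambda)\mu(\lambda)$. The singular parameters have Plancherel measure zero, so $T=T_{\varpi\mu}$.
\end{proof}

\section{Triviality of central multipliers far from $L^2$}\label{s:rigidity}

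We now prove Theorem \ref{th:main}(2). This section is independent of the previous two. Taking adjoints, we may assume $p\geq4$. Fix $T\in\cZ_p(G)$. For $f\in C_c^\infty(G)$, the function $Tf$ is a smooth vector of $L^p(G)$, hence a smooth function. Moreover, $\vartheta(f)=(Tf)(1)$ is a distribution, which determines $T$.

\begin{lemma}\label{le:boundary}
If $f\in C_c^\infty(\Omega)$, then $F=Tf$ vanishes on $G\setminus\Omega$.
\end{lemma}

\begin{proof}
The group $\mathcal N=\bar N\times N$ acts on $G$ by $(\bar n,n)g=\bar ngn^{-1}$. This identifies $\Omega$ with $\mathcal N\times MA$, and $dg$ with $y^{2\rho}d\gamma\,dy$. Put
\[
O_F(y)=\int_{\mathcal N}|F(\gamma y)|^2d\gamma,\qquad y\in MA,
\]
and define $O_f$ in the same way. For a compact set $E\subseteq\mathcal N$, the Marcinkiewicz--Zygmund inequality gives
\[
\Big\|\Big(\int_E|\gamma F|^2d\gamma\Big)^{1/2}\Big\|_p\leq\|T\|\,\Big\|\Big(\int_E|\gamma f|^2d\gamma\Big)^{1/2}\Big\|_p.
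\]
On the orbit of $y$, the inner integral on the left is the convolution of $\mathbf 1_E$ with $\gamma\mapsto|F(\gamma y)|^2$, and similarly on the right. Raise both sides to the power $p$ and divide by $|E|$. By Young's inequality, the right side is then at most $\|T\|^p\int O_f^{p/2}y^{2\rho}dy$, which is finite.

Let $E$ run through homogeneous balls in $\mathcal N$ with radius tending to infinity. For every compact $E_0\subseteq\mathcal N$, the set of $\gamma$ with $\gamma E_0^{-1}\subseteq E$ has measure $(1-o(1))|E|$. Fatou's lemma therefore gives
\begin{equation}\label{eq:orbital}
\int_{MA}O_F(y)^{p/2}\,y^{2\rho}\,dy<\infty.
\end{equation}

Suppose that $F$ does not vanish on $G\setminus\Omega$. This set is the union of the closures of the cells $B\dot s_iN$, where $\dot s_i\in K$ represents the reflection in $\alpha_i$. After translating $f$ by $B\times N$, we may assume that $|F|$ is bounded below on a neighborhood $\mathcal O$ of some $\dot s_i$.

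The standard computation in real rank one shows that each $x\in N_{\alpha_i}$ can be written as $b_xk_x$, with $b_x\in B$ and $k_x\in K$, such that
\begin{itemize}
\item $k_x\to\dot s_i$ as $x\to\infty$;
\item the $A$-component of $b_x$ lies in $\exp(\R\alpha_i^\vee)$;
\item $b_x^{-\rho}=h(x)\asymp(1+|x|)^{-Q}$, where $|x|$ is a homogeneous norm on $N_{\alpha_i}$ and $Q=\dim\fg_{\alpha_i}+2\dim\fg_{2\alpha_i}$ is its homogeneous dimension.
\end{itemize}
Thus, for a sufficiently large constant $C_0$ and small $t>0$, the set
\[
X_t=\{x\in N_{\alpha_i}:t\leq h(x)\leq C_0t\}
\]
has measure comparable to $t^{-1}$. Write $N=N_{\alpha_i}U$, where $U$ corresponds to the other positive roots. Choose small compact neighborhoods $B_0\subseteq B$ and $U_0\subseteq U$ of $1$. For small $t$, the elements
\[
(b\,b_x^{-1})(xu)=b\,k_x\,u,\qquad b\in B_0,\ x\in X_t,\ u\in U_0,
\]
lie in $\mathcal O$. Since the left Haar measure of $B_0b_x^{-1}$ is $h(x)^2$ times that of $B_0$, they fill a set of measure comparable to $t$.

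The $A$-components of the elements $bb_x^{-1}$ lie in a translate $A_t$ of a fixed compact subset of $A$, on which $a^\rho\asymp t$. The sets $A_t$ leave every compact set as $t\to0$. By H\"older's inequality and \eqref{eq:orbital},
\[
t\leq C\int_{MA_t}O_F(y)\,y^{2\rho}dy\leq C\Big(\int_{MA_t}O_F(y)^{p/2}y^{2\rho}dy\Big)^{2/p}t^{2-4/p}=o(t^{2-4/p}).
\]
This is impossible for $p\geq4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(2)]
By Lemma \ref{le:boundary} and translation invariance, $\vartheta$ vanishes on every translate $g_1\Omega g_2$ that does not contain $1$. Let $g\in G$ be noncentral, and put $P=MAN$. Since $G$ has no compact factors, $g$ moves some point $g_2^{-1}P$ of $G/P$. By the Bruhat decomposition, there exist $g_1\in G$ and $w\neq1$ in $W$ with
\[
gg_2^{-1}P=g_1P,\qquad g_2^{-1}P=g_1\dot wP.
\]
As $\Omega=BP$, the translate $g_1\Omega g_2$ contains $g$ but not $1$. Hence $\vartheta$ is supported on the finite center of $G$.

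It follows that $T=\sum_zR(z)D_z$ on $C_c^\infty(G)$, where $z$ runs over the center and the $D_z$ are left-invariant differential operators. For functions of small support, the summands have disjoint supports. Testing on such functions with rapid oscillation shows that every $D_z$ has order zero. Thus $T$ is trivial.
\end{proof}

\appendix

\section{An integrability lemma}\label{app}

Estimates of the following kind are known from the theory of Whittaker functionals; see Beuzart-Plessis \cite[Appendix~B]{BP20}. We give a direct proof of the form needed here, by a limiting construction of the Patterson--Sullivan type.

\begin{lemma}\label{le:integrable}
For every $\epsilon>0$, we have
\[
\int_Nh(x)^{1-\eta}(1+|x|_\ab)^{-\epsilon}\,dx<\infty
\]
for all sufficiently small $\eta>0$.
\end{lemma}

\begin{proof}
Put $N'=[N,N]$. We claim that $\int_{N'}h^{1-\eta_0}<\infty$ for some $\eta_0>0$. Granting this, \eqref{eq:cocycle} shows that the integral of $h^{1-\eta_0}$ over a coset of $N'$ grows at most polynomially on $N/N'$. Hence $h^{1-\eta_0}(1+|x|_\ab)^{-E}$ is integrable on $N$ for some $E>\epsilon$. Put $\theta=\epsilon/E$. Since $h^{1+t}$ is integrable, H\"older's inequality shows that
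\[
h(x)^{1-\theta\eta_0+(1-\theta)t}(1+|x|_\ab)^{-\epsilon}
\]
is integrable for every $t>0$. Taking $t$ small gives the lemma.

Suppose that the claim fails. By \eqref{eq:cocycle}, $h^{1+t}$ is integrable on $N'$ for every $t>0$. By monotone convergence, we may therefore choose $R_j>0$ such that
\[
\chi_j=\min(h^{-1/j},R_jh^{1/j})\quad\text{satisfies}\quad j\leq Z_j:=\int_{N'}h\chi_j<\infty.
\]
Consider the space of continuous functions $v$ on $G$ with $v(bg)=b^{-\rho}v(g)$, which is isomorphic to $C(M\backslash K)$. On it, the positive functionals $I_j(v)=Z_j^{-1}\int_{N'}v\chi_j$ satisfy $I_j(h)=1$. Let $I$ be a weak limit of a subsequence. It is a probability measure on $B\backslash G$, and gives no mass to the open cell because $Z_j\to\infty$.

By \eqref{eq:cocycle}, the ratios $\chi_j(xn)/\chi_j(x)$ and $\chi_j(axa^{-1})/\chi_j(x)$ tend to $1$ uniformly in $x\in N'$, for fixed $n\in N'$ and $a\in A$. Thus $I$ is invariant under $R(N')$, and
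\begin{equation}\label{eq:character}
I(R(a)v)=a^{-\rho}\det(\Ad(a)|_{\fn'})\,I(v)=a^{\rho-\sum_j(\dim\fg_{\alpha_j})\alpha_j}I(v).
\end{equation}
The restriction of $I$ to each Bruhat cell has the same two properties. Choose $w\neq1$ such that the restriction $I_w$ to $B\backslash B\dot wN$ is nonzero. With $N_w=N\cap\dot w^{-1}\bar N\dot w$, we have
\[
I_w(v)=\int_{N_w\backslash N}v(\dot wx)\,d\sigma(x)
\]
for an $N'$-invariant Radon measure $\sigma$. The orbits of $N'$ are the fibers of $N_w\backslash N\to N/N_wN'$, so $\sigma$ is an integral of the invariant measures on these fibers.

Choose $i$ with $w\alpha_i<0$ and put $a=\exp H_i$. Since $\fg_{\alpha_i}\subseteq\fn_w$, conjugation by $a$ is trivial on $N/N_wN'$. It therefore preserves every fiber, and its Jacobian on each fiber is
\[
\det(\Ad(a)|_{\fn/\fn_w})=a^{\rho+w^{-1}\rho}.
\]
Since $v(\dot wxa)=a^{-w^{-1}\rho}v(\dot wa^{-1}xa)$, we get $I_w(R(a)v)=a^\rho I_w(v)$. On the other hand, \eqref{eq:character} gives the factor $a^\rho e^{-\dim\fg_{\alpha_i}}$. This contradiction proves the claim.
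\end{proof}

\end{document}
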